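\documentclass{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\def\BZ{\mathbb Z}
\def\BQ{\mathbb Q}
\def\BR{\mathbb R}
\def\BC{\mathbb C}
\def\BE{\mathbb E}
\def\bQ{\overline{\mathbb Q}}
\def\cC{\mathcal C}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\cT{\mathcal T}
\def\cH{\mathcal H}
\def\ve{\varepsilon}
\def\vol{\operatorname{vol}}
\def\rk{\operatorname{rk}}
\def\St{\operatorname{St}}
\def\Id{\operatorname{Id}}

\begin{document}

\title[Regulators in congruence coverings]{Growth of regulators in congruence coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Hecke eigenlattices of bounded rank, in the congruence coverings attached to definite quaternion algebras, have sub-exponential volume. It follows that the minimal discriminant of an elliptic curve over $\BQ$ of conductor $N$ is $\exp(o(N))$. We also show that L\^e's theorem on regulators of abelian coverings does not extend to arbitrary complexes over free or nilpotent groups.
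\end{abstract}

\maketitle

\section{Introduction}

\subsection{Regulators}
Consider a finite complex of based free abelian groups, with cycles $Z_k$ and saturated boundaries $\overline B_k$. Declare the bases orthonormal. The $k$-th \emph{regulator} is $R_k=\vol(Z_k)/\vol(\overline B_k)$. In the top degree this is the volume of the kernel of an integer matrix. The homology torsion and the combinatorial Ray--Singer torsion are related by
\begin{equation}\label{eq.tors}
\tau^{RS}=\tau^H\prod_kR_k^{(-1)^k}.
\end{equation}

Let $\cC$ be a finite based free $\BZ[\pi]$-complex whose $k$-th $L^2$-homology vanishes, and let $\cC_\Gamma$ be its quotient by a normal subgroup $\Gamma$ of finite index. For $\pi=\BZ^n$, L\^e \cite{Le} proved that
\begin{equation}\label{eq.Le}
\frac{\ln R_k(\cC_\Gamma)}{[\pi:\Gamma]}\longrightarrow0
\end{equation}
as the shortest non-trivial element of $\Gamma$ becomes long. He conjectured the same for hyperbolic groups, and hoped for an extension to elementary amenable groups.

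\subsection{Congruence coverings}
Theorem \ref{thm.3} below shows that \eqref{eq.Le} fails in that generality, so a positive result has to use more structure. The central case is that of congruence coverings \cite{BV,BSV}, where the homology decomposes under Hecke operators. Here the problem is Diophantine already in dimension two. The lattice in $H_1(X_0(N),\BZ)$ belonging to an elliptic curve has volume equal to the modular degree, for the Hodge metric. A polynomial bound for this volume would imply Szpiro's conjecture with some exponent. The general bounds we know of are worse than exponential in $N$.

We work with the combinatorial model of these lattices. Let $q$ be a prime dividing $N$ exactly once. Let $\cO$ be an Eichler order of level $N/q$ in the quaternion algebra over $\BQ$ ramified at $q$ and $\infty$, and let $V$ be its set of invertible right ideal classes. For each $p\nmid N$, the set $V$ is the vertex set of a finite quotient of the $(p+1)$-regular tree, with adjacency operator $T_p$. For fixed $q$ these graphs are congruence coverings of the graph of level $q$.

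A newform $f=\sum a_me^{2\pi imz}$ of weight $2$ on $\Gamma_0(N)$ determines a non-zero function $g_f:V\to\bQ$, unique up to scaling, with $T_pg_f=a_pg_f$ for all $p\nmid N$. The \emph{eigenlattice} $L_f$ consists of the vectors of $\BZ^V$ in the span of the Galois conjugates of $g_f$. When the $a_p$ are rational, $L_f$ is the common kernel of the integer matrices $T_p-a_p$, and $\vol(L_f)$ is a regulator in the sense above.

\subsection{Main results}
Write $h(g_f)$ for the absolute logarithmic height of the line through $g_f$; see Section \ref{sec.height}.

\begin{Thm}\label{thm.1}
As $N\to\infty$, uniformly in $q$ and $f$, one has $h(g_f)=o(N)$. Consequently
$$\ln\vol(L_f)=o(N)\cdot\rk L_f .$$
\end{Thm}

Since $|V|\ge N/24$, this is the analog of \eqref{eq.Le} for eigenlattices of bounded rank. It has the following consequence.

\begin{Thm}\label{thm.2}
Let $E$ run through the elliptic curves over $\BQ$, with conductor $N$ and minimal discriminant $\Delta_E$. Then
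$$\ln|\Delta_E|=o(N).$$
If $j(E)\notin\BZ$, the Faltings height of $E$ is $o(N)$. If $E$ has a prime of multiplicative reduction, the modular degree $m$ of the optimal curve isogenous to $E$ satisfies $\ln m=o(N)$.
\end{Thm}

\begin{remark}
(a) Murty and Pasten \cite{MP} and von K\"anel \cite{vK} bounded these quantities by $O(N\ln N)$ and $O(N(\ln N)^2)$ respectively. Pasten \cite{Pa} obtained $O(N\ln\ln N)$ under the generalized Riemann hypothesis. We know of no earlier sublinear bound valid for all curves. For Frey curves, linear forms in logarithms give a power saving \cite{SY}. Our saving is much smaller, and we do not make it explicit.

(b) We do not prove \eqref{eq.Le} for congruence coverings of hyperbolic $3$-manifolds. Our argument needs Hecke operators that act on cells, and for those manifolds they act only on homology.
\end{remark}

\subsection{Arbitrary complexes}
Let $\cH$ be the integral Heisenberg group.

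\begin{Thm}\label{thm.3}
Suppose $\pi$ is finitely generated, is residually a finite $2$-group, and maps onto $\cH$. Then there are an $L^2$-acyclic complex $\cC=(\BZ[\pi]\to\BZ[\pi])$ and nested normal subgroups $\Gamma_i$ of finite index, with trivial intersection, such that
$$\liminf_{i\to\infty}\frac{\ln R_1(\cC_{\Gamma_i})}{[\pi:\Gamma_i]}\ge\frac{\ln2}2,\qquad
\liminf_{i\to\infty}\frac{\ln\tau^H(\cC_{\Gamma_i})-\ln\tau^{RS}(\cC_{\Gamma_i})}{[\pi:\Gamma_i]}\ge\frac{\ln 2}2 .$$
\end{Thm}

This applies to $\cH$, to non-abelian free groups, and to closed orientable surface groups of genus at least two. Kammeyer \cite{Ka} used the Heisenberg group earlier to disprove the approximation of Fuglede--Kadison determinants. Theorem \ref{thm.3} concerns the other term in \eqref{eq.tors}.

\subsection{On the proofs}
As in \cite{Le}, we place the eigenvector in a subspace of small dimension and small volume. There the subspace comes from torsion cosets. Here it comes from \emph{boxes}, which are products of stars in the trees at all primes up to $X$. On a box, eigenfunctions have only a proportion $O(1/\ln X)$ of the degrees of freedom, but each costs $O(\ln X)$ in height. So covering $V$ by boxes, in the spirit of Shearer's inequality \cite{CGFS}, gives only a linear bound.

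The gain comes from using boxes twice. We choose very large boxes at random, covering a small proportion of $V$. We then show that the relations in much smaller boxes recover almost all remaining values. The differential inequality in this step resembles the area arguments for erasure codes \cite{KKM}. The passage from modular degrees to heights goes back to Frey; see \cite{MP}.

\subsection{Organization of the paper}
Section \ref{sec.height} recalls heights of subspaces. Section \ref{sec.graph} reduces Theorem \ref{thm.1} to finding a small subspace containing $g_f$, and Section \ref{sec.box} constructs one. Theorems \ref{thm.1} and \ref{thm.2} are proved in Section \ref{sec.proofs}, and Theorem \ref{thm.3} in Section \ref{sec.example}.

\section{Volumes and heights of subspaces}\label{sec.height}

\subsection{Definition}
Let $U\subset\bQ^n$ be a subspace with a basis $u_1,\dots,u_r$ over a number field $K$. Its \emph{height} is
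$$h(U)=\sum_v\frac{[K_v:\BQ_v]}{[K:\BQ]}\,\ln\|u_1\wedge\dots\wedge u_r\|_v .$$
Here we use the Euclidean norm at infinite places and the maximum norm at finite places. The following facts are standard \cite[\S2.8]{BG}.
\begin{itemize}
\item The height is non-negative and Galois invariant. If $U$ is defined over $\BQ$, then $h(U)=\ln\vol(U\cap\BZ^n)$.
\item $h(U+U')\le h(U)+h(U')$.
\item A hyperplane has the same height as its equation.
\item $h(U\otimes U')=h(U)\dim U'+h(U')\dim U$.
\end{itemize}
The first two show that the second assertion of Theorem \ref{thm.1} follows from the first.

\subsection{Kernels and images}
Say that a matrix has \emph{size at most $B$}, where $B\ge1$, if its entries are algebraic integers and its operator norm is at most $B$ under every complex embedding.

\begin{lemma}\label{lem.height}
If $\Phi$ has size at most $B$, then
$$h(U\cap\ker\Phi)+h(\Phi U)\le h(U)+(\dim\Phi U)\ln B.$$
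\end{lemma}
\begin{proof}
Choose the basis so that $u_1,\dots,u_k$ span $U\cap\ker\Phi$. At each place,
$$\|u_1\wedge\dots\wedge u_r\|=\|u_1\wedge\dots\wedge u_k\|\cdot\|\bar u_{k+1}\wedge\dots\wedge\bar u_r\|,$$
where the last factor is computed with the quotient norm. Applying $\Phi$ multiplies that factor by at most $B^{r-k}$ at an infinite place, and by at most $1$ at a finite place. Take logarithms and sum.
\end{proof}

\section{Hecke graphs}\label{sec.graph}

Put $n=|V|$ and $g=g_f$, and let $\omega$ be the number of prime factors of $N$. Implied constants are absolute unless indicated, and $N$ is large.

\subsection{Standard facts}
We refer to \cite[Chapters 25, 30, 41]{Vo}. For $x=[I]\in V$ let $\cO_I$ be the left order of $I$, and put $w_x=|\cO_I^\times|/2$. This number divides $12$. The mass formula gives
\begin{equation}\label{eq.n}
N/24\le n\le N\prod_{p\mid N}(1+1/p),\quad\text{so}\quad n\le(\omega+1)N\ \text{ and }\ n\ll N\ln\ln N .
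\end{equation}
The operator $T_p$ is self-adjoint, of norm $p+1$, for the inner product with weights $1/w_x$. The $a_p$ are totally real algebraic integers, and all their conjugates are at most $2\sqrt p$ in absolute value. Hence $T_p-a_p$ has size at most $8p$.

As a Hecke module, $\BC^V$ is the sum of the constants and the $q$-new part of $S_2(\Gamma_0(N))$. Apply Sturm's bound to the forms $\sum_{(m,N)=1}a_me^{2\pi imz}$, which have level $N^3$. Together with multiplicity one, it gives
\begin{equation}\label{eq.sturm}
\bQ\,g=\bigcap_{p\le N^4,\ p\nmid N}\ker(T_p-a_p).
\end{equation}

Let $\cP$ be a finite set of primes not dividing $N$, and fix a right ideal $I$. The ideals that agree with $I$ outside $\cP$, taken up to rational multiples, are the vertices of a product $\cT=\prod_{p\in\cP}\cT_p$ of $(p+1)$-regular trees. Taking classes gives a map $\cT\to V$, under which $T_p$ is the sum over neighbors in $\cT_p$. A \emph{ball} in $\cT$ is a product of balls in the factors.

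\subsection{Short loops}
Let $V(Y)$ be the set of classes $[I]$ such that $\cO_I$ contains a non-scalar element of reduced norm at most $Y$.

\begin{lemma}\label{lem.loops}
\textup{(a)} If $Y\le N^{3/20}$, then $|V(Y)|\ll N^{1/2}$.

\textup{(b)} Put $d=\prod_{p\in\cP}p^{r_p}$. If $[I]\notin V(d^3)$, then the ball of radii $(r_p)$ about $I$ maps injectively to $V$.
\end{lemma}
\begin{proof}
(a) Such an element gives an optimal embedding in $\cO_I$ of an imaginary quadratic order $S$ whose discriminant satisfies $|\delta|\le4Y$. By Eichler's formula \cite[\S30.4]{Vo}, the number of classes admitting one is at most the class number of $S$ times the local embedding numbers $m_p$, $p\mid N$. The class number is at most $|\delta|$, and $m_q\le2$. If $p\ne q$ and $p^e\|N$, then $m_p$ is at most twice the number of roots modulo $p^e$ of the minimal polynomial of a generator of $S$ \cite[\S30.6]{Vo}. So $m_p\le8|\delta|_p^{-1}$. Summing over $\delta$ gives $|V(Y)|\ll Y^38^\omega$, and $8^\omega\ll N^{1/20}$.

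(b) Represent two distinct vertices of the ball by ideals $J,J'$ lying between $dI$ and $I$, whose norms relative to $I$ divide $d$. If $J'=\beta J$, then $\beta$ is not a scalar. Moreover $d\beta I\subset J'\subset I$. So $d\beta$ is a non-scalar element of $\cO_I$ of reduced norm at most $d^3$.
\end{proof}

\subsection{Multiplicities}
Let $p_1<p_2$ be the two smallest primes not dividing $N$, so that $p_2\ll(\omega+2)^2$. Let $W$ be the common kernel of $T_{p_1}-a_{p_1}$ and $T_{p_2}-a_{p_2}$. The following is a two-prime version of a bound of Murty and Sinha \cite{MS}.

\begin{lemma}\label{lem.mult}
$\dim W=o(N/\ln N)$.
\end{lemma}
\begin{proof}
Take $p\in\{p_1,p_2\}$ and put $\alpha=a_p/\sqrt p$. The sum of an eigenfunction over a sphere of radius $j$ in $\cT_p$ is $p^{j/2}\phi_j$ times its value at the center, where
$$\phi_1=\alpha,\qquad\phi_2=\alpha^2-1-1/p,\qquad\phi_{j+1}=\alpha\phi_j-\phi_{j-1}\quad(j\ge2).$$
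For $j\ge2$ the quantity $\phi_j^2-\alpha\phi_j\phi_{j-1}+\phi_{j-1}^2$ is constant. It equals $(1+1/p)^2-\alpha^2/p\ge1/4$. Hence $\phi_{j-1}^2+\phi_j^2\ge1/8$.

Put $r_i=\lfloor\ln N/(40\ln p_i)\rfloor$. By Lemma \ref{lem.loops}, the ball of radii $(r_1,r_2)$ about $x$ is embedded for all but $O(N^{1/2})$ classes $x$. Fix such an $x$, and let $\varphi\in W$ be a unit vector. A sphere of radius $j$ in $\cT_p$ has at most $\frac32p^j$ points. Applying Cauchy--Schwarz on each product of two spheres gives $r_1r_2|\varphi(x)|^2\ll1$.

So the diagonal entry at $x$ of the orthogonal projection onto $W$ is $O(1/r_1r_2)$. Taking the trace and using \eqref{eq.n},
$$\dim W\ll\frac n{r_1r_2}+N^{1/2}\ll\frac{N(\ln\ln N)^3}{(\ln N)^2}.\qedhere$$
\end{proof}

\subsection{From a subspace to the eigenvector}

\begin{proposition}\label{pro.cut}
If $U\subset\bQ^V$ is a subspace containing $g$, then
$$h(g)\le h(U)+O\big((\omega+1)\dim U\big)+o(N).$$
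\end{proposition}
\begin{proof}
Two applications of Lemma \ref{lem.height} give $h(U\cap W)\le h(U)+\dim U\cdot\ln(8p_2)$. Now intersect $U\cap W$ successively with the kernels in \eqref{eq.sturm}. Each drop of the dimension by one adds at most $\ln(8N^4)$ to the height. By Lemma \ref{lem.mult} the total is $o(N)$.
\end{proof}

\section{A growth rate estimate}\label{sec.box}

This section proves the following statement.

\begin{proposition}\label{pro.main}
For every $k$ there is a constant $C_k$ with the following property. If $\ve>0$, $\omega\le k$, and $N$ is large enough in terms of $k$ and $\ve$, then $g$ lies in a subspace $U\subset\bQ^V$ with
$$\dim U\le4\ve n,\qquad h(U)\le C_k\,\ve n .$$
\end{proposition}

Throughout the section $\omega\le k$.

\subsection{Stars and boxes}
For a vertex $c$ of $\cT_p$, the \emph{star} $\St(c)$ consists of the $p+1$ neighbors of $c$, together with $c$ itself if $a_p\neq0$. The neighbors are its \emph{leaves}. Its cardinality $s_p$ is $p+1$ or $p+2$. Note that $y\in\St(c)$ if and only if $c\in\St(y)$.

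Let $\cP$ be the set of primes $p\le X$ not dividing $N$, where $X\ge2$. For $c\in\cT$ define the \emph{box}
$$F=F(c)=\prod_{p\in\cP}\St(c_p).$$
Let $\Lambda_p\subset\bQ^{\St(c_p)}$ be the hyperplane on which the sum over the leaves equals $a_p$ times the value at the center. The pull-back of $g$ to $F$ lies in $\Lambda=\bigotimes_p\Lambda_p$.

\begin{lemma}\label{lem.box}
$\dim\Lambda\ll_k|F|/\ln X$ and $h(\Lambda)\ll_k|F|$.
\end{lemma}
\begin{proof}
We have $\dim\Lambda=|F|\prod_p(1-1/s_p)$, and at most $k$ primes below $X$ are missing from $\cP$. So the first bound follows from Mertens' theorem. The equation of $\Lambda_p$ has height at most $\frac12\ln(6p)$, and $\dim\Lambda_p\ge p$. Therefore
$$h(\Lambda)\le\dim\Lambda\sum_{p\le X}\frac{\ln(6p)}{2p}\ll\dim\Lambda\cdot\ln X.\qedhere$$
\end{proof}

\subsection{How other stars meet a given star}
Fix $c\in\cT_p$. Let $Q_p$ be the Euclidean quotient of $\BR^{\St(c)}$ by the constant vectors, and let $e_y\in Q_p$ be the image of the basis vector at $y$. For $c'\in\cT_p$, let $P(c')$ be the orthogonal projection onto the span of the $e_y$ with $y\in\St(c)\cap\St(c')$.

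\begin{lemma}\label{lem.frame}
One has
$$\frac1{s_p}\sum_{c'}P(c')\ge\theta_p\Id,\qquad\text{where }\ \theta_p=1+\frac p{(p+1)(p+2)} .$$
\end{lemma}
\begin{proof}
Let $P_y$ be the projection onto $\BR e_y$. The $e_y$ are the vertices of a regular simplex, so $\sum_yP_y=\frac{s_p}{s_p-1}\Id$. The vertex $c'=c$ contributes $\Id$. For each leaf $y$ there are $p$ vertices $c'$ at distance two from $c$ whose star meets $\St(c)$ exactly in $y$.

If $a_p=0$ there are no other contributions. The sum is then $(p+2)\Id$, and $\frac{p+2}{p+1}\ge\theta_p$.

If $a_p\ne0$, each leaf $c'$ also contributes the projection onto the span of $e_c$ and $e_{c'}$. The projections of these $p+1$ vectors $e_{c'}$ to $e_c^\perp$ again form a regular simplex. So the whole sum is
$$\Id+p\Big(\frac{p+2}{p+1}\Id-P_c\Big)+(p+1)P_c+\frac{p+1}p(\Id-P_c).$$
Its eigenvalue on $e_c$ is $p+2+\frac p{p+1}=s_p\theta_p$. Its eigenvalue on $e_c^\perp$ exceeds $p+3$.
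\end{proof}

\subsection{A few random boxes span}
Fix a box $F=F(c)$. Put $Q=\bigotimes_pQ_p$, and $e_y=\bigotimes_pe_{y_p}$ for $y\in F$. Say that $S\subset F$ \emph{determines} $y$ if $e_y$ lies in the span of the $e_z$, $z\in S$.

In that case $e_y=\sum_{z\in S}b_ze_z$ with $b_z\in\BQ$. Let $\gamma(z)$ be the product of the numbers $-a_p$ over those $p$ with $z_p=c_p$. It is non-zero by the definition of a star. The function $\gamma g$ has sum zero along every coordinate line of $F$, so it defines a linear form on $Q$. Hence
\begin{equation}\label{eq.rule}
g(y)=\sum_{z\in S}b_z\,\frac{\gamma(z)}{\gamma(y)}\,g(z).
\end{equation}

Give each vertex $c'\in\cT$ an independent exponential waiting time of rate $1/|F|$. Let $S_t$ be the union of the sets $F\cap F(c')$ over the vertices whose time is at most $t$. Let $\nu(t)$ be the expected number of points of $F$ not determined by $S_t$.

\begin{lemma}\label{lem.span}
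Given $\ve>0$, if $X$ is large enough in terms of $k$ and $\ve$, then $\nu(2\ve)\le\ve|F|$.
\end{lemma}
\begin{proof}
Let $U_t\subset Q$ be spanned by the $e_z$ with $z\in S_t$, and let $u(t)$ be its expected codimension. Let $E(c')$ be spanned by the $e_z$ with $z\in F\cap F(c')$. Then
\begin{equation}\label{eq.der}
-u'(t)=\frac1{|F|}\sum_{c'}\BE\,\dim\big((U_t+E(c'))/U_t\big).
\end{equation}
We bound the right side from below in two ways.

First, the orthogonal projection onto $E(c')$ is $\bigotimes_pP(c'_p)$. The dimension in \eqref{eq.der} is the rank of its product with the projection onto $U_t^\perp$, and this rank is at least the trace of that product. By Lemma \ref{lem.frame}, $-u'\ge\Theta u$, where $\Theta=\prod_p\theta_p$. Hence
$$u(\ve)\le e^{-\ve\Theta}|F|.$$

Second, in each factor assign to a leaf of $\St(c_p)$ its $p$ neighbors other than $c_p$. If $c_p\in\St(c_p)$, assign to it $p$ of its own neighbors. Taking products, each $y\in F$ is assigned $\prod_pp$ vertices $c'$ with $y\in F(c')$, and different points receive disjoint sets. If $y$ is not determined, each of its vertices contributes at least $1$ to the sum in \eqref{eq.der}. So $-u'(t)\ge\nu(t)\prod_p(p/s_p)$.

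The function $\nu$ is non-increasing. Integrating over $[\ve,2\ve]$ gives
$$\nu(2\ve)\le\ve^{-1}e^{-\ve\Theta}\prod_p(1+2/p)\cdot|F|.$$
By Mertens' theorem, $\Theta\gg_k\ln X$ and the product is $O((\ln X)^2)$. The lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{pro.main}}
We use two bounds $X_2\le X_1$. Let $\cP_2\subset\cP_1$ be the corresponding sets of primes, and $F_2,F_1$ the corresponding boxes. We work in the product $\cT$ of the trees at $\cP_1$. A box $F_2(c)$ has coordinate $c_p$ at the primes outside $\cP_2$.

\subsubsection*{Choice of constants}
Choose $X_2$ as in Lemma \ref{lem.span}. For the box $F_2$ there are only finitely many pairs $(S,y)$ and finitely many shapes $(s_p)$. Fix rational coefficients $b_z$ in each case, and let $D$ be a common denominator. Put
$$\lambda=D\prod_{p\in\cP_2,\ a_p\ne0}a_p .$$
After multiplication by $\lambda$, the coefficients in \eqref{eq.rule} are algebraic integers whose conjugates are bounded in terms of $X_2$.

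Consider matrices whose non-zero entries are such numbers, with at most $\prod_{p\le X_2}(p+2)^2$ non-zero entries in each row and each column. They all have size at most $e^H$, where $H\ge1$ depends only on $X_2$.

Let $\Lambda$ be the solution space for the box $F_1$. By Lemma \ref{lem.box} we can choose $X_1$, depending only on $k$ and $\ve$, so that
\begin{equation}\label{eq.X1}
H\dim\Lambda\le|F_1|.
\end{equation}

\subsubsection*{The random choice}
Give each class in $V$ an independent exponential waiting time of rate $1/|F_1|$, and call it \emph{chosen} if its time is at most $2\ve$. Let $A$ be the set of chosen classes, so that $\BE|A|\le2\ve n/|F_1|$. A class is \emph{covered} if it lies in the image of a box $F_1$ centered at a chosen class.

A class $v$ is \emph{recovered} if it is the class of a point $y$ of some box $F_2(c)$, and the covered points of $F_2(c)$ determine $y$. Let $Z\subset V$ be the set of classes that are not recovered. We claim that
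\begin{equation}\label{eq.Z}
\BE|Z|\le2\ve n .
\end{equation}

Suppose the ball of radius $3$ about $c$ is embedded in $V$. The centers $c'$ for which $F_1(c')$ meets $F_2(c)$ lie in this ball, so their waiting times are independent. The intersection is
$$\prod_{p\in\cP_2}\big(\St(c_p)\cap\St(c'_p)\big).$$
For each value of $(c'_p)_{p\in\cP_2}$ there are exactly $|F_1|/|F_2|$ choices of the other coordinates, namely those with $c'_p\in\St(c_p)$. Their minimum waiting time has rate $1/|F_2|$. This is the process of Lemma \ref{lem.span}. So the expected number of points of $F_2(c)$ with class in $Z$ is at most $\ve|F_2|$.

If the ball of radius $4$ about $v$ is embedded, then $v$ lies in $|F_2|$ boxes with distinct centers of the kind just considered. By double counting, the expected number of such $v$ in $Z$ is at most $\ve n$. By Lemma \ref{lem.loops} the other classes number $O(N^{1/2})$, which is at most $\ve n$ for large $N$. This proves \eqref{eq.Z}.

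We may therefore fix an outcome with
\begin{equation}\label{eq.outcome}
|A|\,|F_1|+|Z|\le4\ve n .
\end{equation}

\subsubsection*{The subspace}
The pull-backs of $g$ to the chosen boxes form a vector
$$\tilde g\in\Lambda^{A}\subset\bQ^{A\times F_1}.$$
For each covered class select one coordinate in $A\times F_1$ lying over it. For each recovered class select one formula \eqref{eq.rule}, and multiply it by $\lambda$. These formulas define a matrix
$$\Phi:\bQ^{A\times F_1}\to\bQ^{V\setminus Z}\qquad\text{with}\qquad\Phi\tilde g=\lambda\,g|_{V\setminus Z}.$$
We may use embedded boxes $F_2(c)$ only, since the proof of \eqref{eq.Z} did so. Then each row has at most $|F_2|$ non-zero entries, each of them a coefficient from \eqref{eq.rule} times $\lambda$. A column is used only by classes within distance two of its own class in each tree at $\cP_2$. There are at most $\prod_{p\le X_2}(p+2)^2$ of these. So $\Phi$ has size at most $e^H$.

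Put $U=\Phi(\Lambda^A)\oplus\bQ^Z$. It contains $g$, and $\dim U\le4\ve n$ by \eqref{eq.outcome}. The summand $\bQ^Z$ has height zero. By Lemma \ref{lem.height}, Lemma \ref{lem.box}, \eqref{eq.X1} and \eqref{eq.outcome},
$$h(U)\le|A|\big(h(\Lambda)+H\dim\Lambda\big)\ll_k|A|\,|F_1|\le4\ve n .$$
This proves the proposition. \qed

\section{Proofs of Theorems \ref{thm.1} and \ref{thm.2}}\label{sec.proofs}

\subsection{Levels with many prime factors}

\begin{lemma}\label{lem.AL}
$h(g)\le O\big((\omega+1)^22^{-\omega/10}N\big)+o(N)$.
\end{lemma}
\begin{proof}
For each divisor $M>1$ of $N$ that is prime to $N/M$, there is an Atkin--Lehner involution $[I]\mapsto[I\mathfrak P_M]$ of $V$. Here $\mathfrak P_M$ is a two-sided ideal of reduced norm $M$ that is not generated by a scalar. These involutions commute with the $T_p$, so they preserve $g$ up to sign. A fixed point lies in $V(M)$.

Put $j=\lfloor\omega/10\rfloor$. The $j$ smallest prime powers exactly dividing $N$ have product at most $N^{1/10}$. Their involutions generate a group of order $2^j$, which acts freely outside $V(N^{1/10})$.

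Let $U$ be the space of functions that transform under this group as $g$ does. It has a basis of signed orbit sums. By Lemma \ref{lem.loops},
$$\dim U\le2^{-j}n+O(N^{1/2}),\qquad h(U)\le j\dim U .$$
Now apply Proposition \ref{pro.cut} and \eqref{eq.n}.
\end{proof}

\subsection{Proof of Theorem \ref{thm.1}}
Fix $\eta>0$. By Lemma \ref{lem.AL} there is $k$ such that $h(g)\le\eta N+o(N)$ whenever $\omega>k$. For $\omega\le k$, Propositions \ref{pro.cut} and \ref{pro.main}, with \eqref{eq.n}, give $h(g)\le O_k(\ve N)+o(N)$ for every $\ve>0$. Hence $\limsup h(g)/N\le\eta$. All estimates are uniform in $q$ and $f$, and $\eta$ is arbitrary. \qed

\subsection{Proof of Theorem \ref{thm.2}}
Write $h_F$ for the Faltings height. We use modularity and the following standard facts, for which see \cite{MP,Pa}.
\begin{itemize}
\item $h_F$ varies by $O(1)$ in an isogeny class over $\BQ$.
\item $\ln|\Delta_E|\le12h_F(E)+O(1)$.
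\item An optimal curve of modular degree $m$ satisfies $h_F(E)\le\frac12\ln m+O(1)$.
\end{itemize}

Suppose first that $E$ has multiplicative reduction at $q$. We may take $E$ optimal. Put $c_q=v_q(\Delta_E)$.

The character group of the toric part of $J_0(N)$ at $q$ is the group of degree zero divisors on $V$. The monodromy pairing is diagonal, with entries $w_x$ \cite[\S3]{Ri}. Let $g'=\sum g'_x[x]$ generate the eigenline of the newform of $E$ in this group. By Takahashi's formula \cite[Theorem 2.3]{Ta}, the number $c_q\langle g',g'\rangle/m$ is the square of the order of the image of the map between component groups. In particular
$$m\le c_q\sum_xw_x(g'_x)^2 .$$
The integer vector $(w_xg'_x)$ is proportional to $g_f$, and the greatest common divisor of its entries divides $12$. Hence $m\le144\,c_q\,e^{2h(g_f)}$. Since $c_q\le\log_2|\Delta_E|$, for an absolute constant $C$ we get
$$2h_F(E)-C\le\ln m\le2h(g_f)+\ln\big(h_F(E)+C\big)+C .$$
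By Theorem \ref{thm.1}, each of $h_F(E)$, $\ln m$ and $\ln|\Delta_E|$ is $o(N)$.

Next suppose that a prime $q$ divides the denominator of $j(E)$. Some twist of $E$, by a character of order at most two unramified at the other primes, has multiplicative reduction at $q$. Its conductor divides $N$, and its Faltings height differs from that of $E$ by $O(\ln q)$. So the first case applies.

Finally, if $j(E)\in\BZ$, then $E$ has potentially good reduction everywhere. The exponents $v_p(\Delta_E)$ are then absolutely bounded, and $\ln|\Delta_E|\ll\ln N$. \qed

\section{Proof of Theorem \ref{thm.3}}\label{sec.example}

\subsection{The complex and the coverings}
Let $x,y\in\pi$ lift the standard generators of $\cH$. Let the differential of $\cC$ be right multiplication by $(y-2)(x-1)$. On $\ell^2(\pi)$ the operator $y-2$ is invertible, and $x-1$ is injective with dense image. So $\cC$ is $L^2$-acyclic.

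Let $G_0$ be a quotient of $\pi$ that is a finite $2$-group, of exponent $m$. Let $r\ge4m^2$ be a power of $2$, and let $\cH_r$ be the Heisenberg group over $\BZ/r$. Put $G=G_0\times\cH_r$ and $\Gamma=\ker(\pi\to G)$. Letting $G_0$ and $r$ increase, we obtain a nested sequence with trivial intersection.

As a right $\pi$-module, $\BZ[G]$ is an orthogonal sum of copies of $\BZ[\pi/\Gamma]$. If $K$ is the kernel of $(y-2)(x-1)$ on $\BZ[G]$, then
$$\frac{\ln R_1(\cC_\Gamma)}{[\pi:\Gamma]}=\frac{\ln\vol(K)}{|G|}.$$
Also $R_0\le1$, so by \eqref{eq.tors} the second inequality of the theorem follows from the first.

\subsection{The volume of the kernel}
Both $x$ and $y$ have order $r$ in $G$. Let $L\subset\BZ[G]$ be the lattice of $x$-invariant vectors, which has rank $|G|/r$. Put
$$J=\BZ[G]/\BZ[G](y-2)\cong\big(\BZ/(2^r-1)\big)^{|G|/r}.$$
Then $K(y-2)$ is the kernel of $L\to J$. Since $\|y-2\|\le3$ and $\vol(L)\ge1$,
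\begin{equation}\label{eq.K}
3^{|G|/r}\vol(K)\ge|\operatorname{Im}(L\to J)| .
\end{equation}
Let $z$ generate the center of $\cH_r$, and put $e=(1-z^{r/2})/2$. The element $z^{r/2}$ permutes the cosets of $\langle y\rangle$ without fixed points, so $|eJ|=(2^r-1)^{|G|/2r}$.

\begin{lemma}
The image of $L$ in $J$ contains $eJ$.
\end{lemma}
\begin{proof}
Since $J$ has odd order, we may check this after tensoring with $R=\BZ[\frac12,e^{2\pi i/r}]$. Decompose $eR[\cH_r]$ into eigenspaces of $z$ and $x$. This shows that it is a direct sum of modules $\Omega$ with a basis $\delta_j$, $j\in\BZ/r$, such that
$$\delta_jx=\zeta^j\delta_j,\qquad\delta_jy=\delta_{j+1},$$
where $\zeta$ is a primitive $r$-th root of unity.

In the cokernel of $y-2$ on $R[G_0]\otimes\Omega$ we have
$$v\otimes\delta_j=2^j\,vy^{-j}\otimes\delta_0 .$$
So this cokernel is generated by the vectors $v\otimes\delta_0$, with $v$ an eigenvector of $x$.

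The eigenvalue of such a $v$ is $\zeta^{-j}$, where $j$ is divisible by $r/m$, and hence by $m$. Then $v\otimes\delta_j$ is $x$-invariant. Since $y^j=1$ in $G_0$, its class is $2^jv\otimes\delta_0$. As $2$ is invertible, the invariant vectors generate the cokernel.
\end{proof}

By \eqref{eq.K} and the lemma,
$$\frac{\ln\vol(K)}{|G|}\ge\frac{\ln(2^r-1)}{2r}-\frac{\ln3}r .$$
The right side tends to $\frac12\ln2$, which proves Theorem \ref{thm.3}. \qed

\end{document}
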